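\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\Act}{\mathcal A}
\newcommand{\GG}{\mathcal G}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\Stop}{\mathsf{Stop}}
\newcommand{\Next}{\mathsf{Next}}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\Tilt}{\mathsf{Tilt}}
\newcommand{\Tree}{\mathsf{Tree}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Jones' square function without density assumptions]{Jones' square function and rectifiability without density assumptions}
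\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Radon measure in $\R^d$ is carried by countably many Lipschitz images of $\R^n$ whenever its Jones square function, with the $L^2$ coefficients normalized by the mass of the ball, is finite almost everywhere. No density, doubling or absolute continuity hypothesis is made. A truncated form of the result contains the criterion of Azzam and Tolsa and weakens the square function hypothesis of Edelen, Naber and Valtorta. We also show that neither the normalization nor the $L^2$ norm can be relaxed, and that for $n\ge2$ the sizes of the $\beta$ coefficients and of the densities do not determine whether a measure is carried by Lipschitz images.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $0<n<d$. By a \emph{Lipschitz image} we mean a set $f([0,1]^n)$, where $f:[0,1]^n\to\R^d$ is Lipschitz. A Radon measure $\mu$ in $\R^d$ is \emph{Federer $n$-rectifiable} if it vanishes outside a countable union of Lipschitz images, and \emph{$n$-rectifiable} if in addition $\mu\ll\HH^n$. It is \emph{purely unrectifiable} if it vanishes on every Lipschitz image.

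For $x\in\supp\mu$, $r>0$ and $1\le p<\infty$, put
\[
\Theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad
\beta_{\mu,p}(x,r)^p=\inf_L\frac1{r^n}\int_{B(x,r)}\Big(\frac{\dist(y,L)}r\Big)^p d\mu(y),
\]
where balls are closed and $L$ runs over the affine $n$-planes. Let $\Theta^{n,*}(x,\mu)$ and $\Theta^n_*(x,\mu)$ be the upper and lower limits of $\Theta_\mu(x,r)$ as $r\to0$. The coefficients $\beta_{\mu,p}$ are the integral versions, due to David and Semmes \cite{DS}, of those in Jones' traveling salesman theorem \cite{J}. Replacing $r^{-n}$ by $\mu(B(x,r))^{-1}$ in front of the integral gives the \emph{mass-normalized} coefficients
\[
b_{\mu,p}(x,r)=\frac{\beta_{\mu,p}(x,r)}{\Theta_\mu(x,r)^{1/p}}\le1,\qquad b_\mu=b_{\mu,2}.
\]

Azzam and Tolsa \cite{AT} proved that a finite measure $\mu$ is $n$-rectifiable if $0<\Theta^{n,*}(x,\mu)<\infty$ and
\begin{equation}\label{eq:AT}
\int_0^1\beta_{\mu,2}(x,r)^2\,\frac{dr}r<\infty
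\end{equation}
for $\mu$-a.e.\ $x$. This removed a lower density assumption from theorems of Pajot \cite{Pa} and of Badger and Schul \cite{BS2}. The converse is due to Tolsa \cite{To1}. Edelen, Naber and Valtorta \cite{ENV} then showed that \eqref{eq:AT} and $\Theta^{n,*}>0$ force $\mu$ to be concentrated on a rectifiable set, and that $\mu$ is $n$-rectifiable if also $\Theta^n_*<\infty$; see \cite{To2} for another proof of the last statement.

As recorded in \cite{AT}, Jones conjectured in 2000 that a condition of this type should imply Federer rectifiability for arbitrary Radon measures. For $n=1$, Lerman \cite{Le} constructed curves of large mass from bounds on a modified Jones function. Badger and Schul \cite{BS3} characterized the Federer $1$-rectifiable measures by positive lower density together with a square function built from larger, anisotropic coefficients. For pointwise doubling measures they showed that the ordinary coefficients suffice, with the weight $1/\Theta_\mu$ on $b_\mu^2$. Martikainen and Orponen \cite{MO} proved that this last statement fails without doubling. For $n\ge2$, singular measures have been treated under growth conditions on $\mu(B(x,r))$, for example when the upper local dimension is less than $n$; see \cite{BK,BS4,Ba}.

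Our main result gives the implication conjectured by Jones, for the ordinary centered coefficients and in all dimensions.

\begin{theorem}\label{thm:main}
Let $\mu$ be any Radon measure in $\R^d$. If
\begin{equation}\label{eq:main}
\int_0^1 b_\mu(x,r)^2\,\frac{dr}r<\infty\qquad\text{for $\mu$-a.e.\ }x,
\end{equation}
then $\mu$ is Federer $n$-rectifiable.
\end{theorem}

To our knowledge this is new even for $n=1$. It is the case $\tau=0$ of the next theorem, in which scales of low density may be ignored. Set
\[
J_\mu(x;\tau,s)=\int_{\{0<r<s:\ \Theta_\mu(x,r)>\tau\}}b_\mu(x,r)^2\,\frac{dr}r .
\]

\begin{theorem}\label{thm:trunc}
There is $c_0=c_0(n,d)>0$ with the following property. Let $\mu$ be a Radon measure in $\R^d$ and let $E$ be a Borel set. Suppose that for $\mu$-a.e.\ $x\in E$ there is a finite number $\tau=\tau(x)$ with
\[
0\le\tau\le c_0\,\Theta^{n,*}(x,\mu)\qquad\text{and}\qquad J_\mu(x;\tau,1)<\infty .
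\]
Then $\mu|_E$ is Federer $n$-rectifiable.
\end{theorem}

\begin{coro}\label{cor}
Let $\mu$ be a Radon measure in $\R^d$.
\begin{itemize}
\item[(a)] The measure $\mu$ is Federer $n$-rectifiable if, for $\mu$-a.e.\ $x$,
\[
\Theta^{n,*}(x,\mu)>0\qquad\text{and}\qquad\int_0^1\frac{\beta_{\mu,2}(x,r)^2}{1+\Theta_\mu(x,r)}\,\frac{dr}r<\infty .
\]
\item[(b)] If $\mu\ll\HH^n$, then $\mu$ is $n$-rectifiable if and only if \eqref{eq:main} holds.
\end{itemize}
\end{coro}

Since $\Theta^{n,*}<\infty$ a.e.\ implies $\mu\ll\HH^n$, part (a) contains the theorem of \cite{AT}. Its hypothesis is weaker than that of \cite{ENV} by the factor $1+\Theta_\mu$. Moreover, the part of $\mu$ that is singular to $\HH^n$ is covered by Lipschitz images too, which does not follow from having a carrying set that is rectifiable up to an $\HH^n$-null set. Part (b) is false with \eqref{eq:AT} in place of \eqref{eq:main}, as Lebesgue measure shows.

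The proof also gives a quantitative statement.

\begin{theorem}\label{thm:quant}
Let $\mu$ be a probability measure on $[0,1)^d$ and $0<\eta\le1$. There is a map $f:[0,1]^n\to\R^d$ with Lipschitz constant at most $C\eta^{-1/n}$ such that
\[
\mu\big(\R^d\setminus f([0,1]^n)\big)\le\eta+C\iint_0^\infty b_\mu(x,r)^2\,\frac{dr}r\,d\mu(x),
\]
where $C=C(n,d)$.
\end{theorem}

As in \cite{AT}, we use a corona decomposition. The alternative between cubes where the mass spans an $n$-plane and cubes where it gathers near an $(n-1)$-plane comes from \cite{AT} and \cite{ENV}, and our estimate for tilted planes is a version of an argument of David and Semmes \cite{DS} and L\'eger \cite{Lg}. There are two further ingredients. First, we sum the quantity $(\text{mass}\times\text{side length}^n)^{1/2}$ over the top cubes. This sum decays geometrically from one generation to the next, whether the density goes up or down. Second, the points that lie in infinitely many top cubes may now carry all the mass, so they must be parametrized. Following \cite{BS4}, we place finite sets in $\R^n$ without decreasing distances and pass to a limit. To make room for the successive generations we use a monotone transport map.

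\medskip
Our remaining results concern sharpness.

\begin{theorem}\label{thm:sharp}
Let $\omega:(0,\infty)\to[0,1]$ be a Borel function and $1\le p\le2$. In each of the following cases there is a purely unrectifiable, compactly supported probability measure $\mu$ in $\R^d$ such that
\[
\int_0^1b_{\mu,p}(x,r)^2\,\omega(\Theta_\mu(x,r))\,\frac{dr}r<\infty\qquad\text{for $\mu$-a.e.\ }x:
\]
\begin{itemize}
\item[(a)] $p=2$ and $\omega(t)\to0$ as $t\to\infty$; here we can also have $\Theta^{n,*}=\infty$ a.e.;
\item[(b)] $p=2$ and $\omega(t)\to0$ as $t\to0$;
\item[(c)] $p<2$ and $\omega\equiv1$.
\end{itemize}
\end{theorem}

Suppose that $\omega$ is positive, continuous, and has limits at $0$ and $\infty$. By the results above, the square function weighted by $\omega$, with $p=2$, is a sufficient condition for all Radon measures exactly when both limits are positive. It is sufficient for all measures of positive upper density exactly when the limit at $\infty$ is positive. The construction adapts the lacunary stacks of segments from \cite{MO}. The failure of $p<2$ for the coefficients $\beta_{\mu,p}$ is due to Tolsa \cite{To2}.

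Condition \eqref{eq:main} is not necessary for singular measures. One might hope for a necessary and sufficient variant, as in \cite{BS3}. For $n\ge2$ no such variant can depend only on the orders of magnitude of $\beta_{\mu,2}$ and $\Theta_\mu$, even among doubling measures.

\begin{theorem}\label{thm:nogo}
Let $2\le n<d$. There are compactly supported probability measures $\mu_1,\mu_2$ in $\R^d$ such that
\[
\Theta_{\mu_i}(x,r)\sim\Big(\log\frac1r\Big)^2,\qquad b_{\mu_i}(x,r)\sim1
\qquad\text{for }x\in\supp\mu_i,\ 0<r<\tfrac12,\ i=1,2,
\]
where $\mu_1$ is supported on a Lipschitz image and $\mu_2$ is purely unrectifiable.
\end{theorem}

In particular, the theorem of \cite{BS3} on doubling measures does not extend to $n\ge2$. Alberti and Cs\"ornyei showed, in unpublished work reported in \cite[Section 1]{BS4}, that a Cantor set very similar to $\supp\mu_2$ is not contained in a Lipschitz image; see also \cite{AC}. We need the stronger fact that Lipschitz images have measure zero. The problem of characterizing Federer rectifiability for $n\ge2$ by other pointwise quantities (see \cite{Ba}) is not solved here.

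Sections \ref{sec:cubes} and \ref{sec:glue} contain the notation and the gluing lemma. The Main Lemma is stated in Section \ref{sec:ML}, applied in Section \ref{sec:proof}, and proved in Section \ref{sec:MLproof}. The examples are in Section \ref{sec:ex}, and an elementary lemma on planes is proved in the Appendix.

Constants $c,C$, and those implicit in $\lesssim$ and $\sim$, depend only on $n$ and $d$. Further dependence is shown by a subscript.

\section{Dyadic cubes}\label{sec:cubes}

We use the usual half-open dyadic cubes of $\R^d$. A cube $Q$ has center $z_Q$ and side length $\ell(Q)$, and $aQ$ is the concentric cube of side length $a\ell(Q)$. Fix an odd integer $M>100\sqrt d$, depending only on $d$, and set
\[
K=40\sqrt d\,M,\qquad Q^*=2MQ .
\]
Thus $MQ$ is a union of dyadic cubes of side length $\ell(Q)$, and $Q\subset R$ implies $KQ\subset KR$.

Given a finite Borel measure $\nu$, we write
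\begin{gather*}
\Theta(Q)=\frac{\nu(KQ)}{\ell(Q)^n},\qquad w(Q)=\big(\nu(KQ)\,\ell(Q)^n\big)^{1/2}=\Theta(Q)^{1/2}\ell(Q)^n,\\
e(Q)=\inf_L\int_{3Q^*}\Big(\frac{\dist(y,L)}{\ell(Q)}\Big)^2d\nu(y),
\end{gather*}
and we choose an $n$-plane $L_Q$ attaining the infimum.

\section{Gluing Lipschitz maps}\label{sec:glue}

For a finite set $Z\subset\R^d$ and $\ell>0$, let $\VV(Z,\ell)=N\ell^n$, where $N\ge0$ is the least number of $1$-Lipschitz maps $[0,\ell]^n\to\R^d$ whose images cover $Z$. This quantity is subadditive in $Z$.

We use two classical theorems. By Kirszbraun's theorem \cite[2.10.43]{Fe}, a $1$-Lipschitz map from a subset of $\R^n$ into $\R^d$ has a $1$-Lipschitz extension to $\R^n$. By Brenier's theorem \cite{Br}, if $\Omega\subset\R^n$ is a cube and $\sigma$ is a compactly supported measure of total mass $|\Omega|$, then the gradient of some convex function pushes Lebesgue measure on $\Omega$ forward to $\sigma$.

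\begin{lemma}\label{lem:glue}
Let $\Lambda\ge1$ and $\ell>0$. For $1\le i\le m$, let $Z_i\subset\R^d$ be finite, let $0<\ell_i\le\ell$, and let $u_i\in\R^n$. Suppose that the points $u_i$ lie in a ball of radius $\Lambda\ell$, that $\diam Z_i\le\Lambda\ell_i$, and that
\begin{equation}\label{eq:gluehyp}
|x-y|+\ell_i+\ell_j\le\Lambda|u_i-u_j|\qquad\text{for }i\ne j,\ x\in Z_i,\ y\in Z_j .
\end{equation}
Then
\[
\VV\Big(\bigcup_iZ_i,\ell\Big)\lesssim_\Lambda\ell^n+\sum_i\VV(Z_i,\ell_i).
\]
\end{lemma}

\begin{proof}
We may assume that every $Z_i$ is nonempty, so that the $u_i$ are distinct. Write $\VV(Z_i,\ell_i)=N_i\ell_i^n$, and let $f_{i,a}$, $1\le a\le N_i$, be the corresponding maps. Put $\kappa=\Lambda+\sqrt n$ and $v_i=N_i(2\kappa\ell_i)^n$, and let $\Omega\subset\R^n$ be a cube of volume $\sum_iv_i$. Apply Brenier's theorem to $\sum_iv_i\delta_{u_i}$. Since the gradient of a convex function is monotone, we obtain sets $\Omega_i\subset\Omega$ with $|\Omega_i|=v_i$ and
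\begin{equation}\label{eq:mono}
\langle p-q,u_i-u_j\rangle\ge0\qquad\text{for }p\in\Omega_i,\ q\in\Omega_j .
\end{equation}
Fewer than $N_i$ balls of radius $\kappa\ell_i$ cannot cover $\Omega_i$. So there are points $p_{i,a}\in\Omega_i$, $1\le a\le N_i$, at mutual distances greater than $\kappa\ell_i$. Consider the cubes
\[
I_{i,a}=p_{i,a}+\sqrt n\,\Lambda u_i+[0,\ell_i]^n .
\]
If $a\ne a'$, then $\dist(I_{i,a},I_{i,a'})\ge\Lambda\ell_i\ge\diam Z_i$. If $i\ne j$, then by \eqref{eq:mono} and \eqref{eq:gluehyp},
\[
\dist(I_{i,a},I_{j,a'})\ge\sqrt n\,\big(\Lambda|u_i-u_j|-\ell_i-\ell_j\big)\ge|x-y|\qquad\text{for }x\in Z_i,\ y\in Z_j .
\]
Translate each $f_{i,a}$ to $I_{i,a}$ and restrict it to the preimage of $Z_i$. By the two inequalities above, these restrictions form a single $1$-Lipschitz map onto $\bigcup_iZ_i$, which we extend to $\R^n$. All the $I_{i,a}$ lie in a cube of side length $|\Omega|^{1/n}+C_\Lambda\ell$. That cube is covered by $\lesssim_\Lambda1+|\Omega|/\ell^n$ cubes of side length $\ell$, and the lemma follows.
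\end{proof}

\section{The Main Lemma}\label{sec:ML}

Let $\rho\le1/K$ be a power of $2$, to be fixed in the next section, and set
\[
A=\rho^{\,n-d-1}.
\]
We work down to a smallest scale $\delta$, also a power of $2$, so that all families of cubes are finite. No constant will depend on $\delta$.

\begin{mainlemma}\label{ML}
Let $\nu$ be a finite Borel measure and $G$ a Borel set. Let $R$ be a dyadic cube meeting $G$, with $\ell(R)>\delta$ and $\Theta(R)>0$. There are finite families $\Next(R)$ and $\Reg(R)$ of dyadic subcubes of $R$ meeting $G$, a finite set $X(R)\subset R$, and a Borel set $W(R)\subset R$, with the following properties.
\begin{itemize}
\item[(a)] The cubes of $\Next(R)$ are pairwise disjoint proper subcubes of $R$, and none of them contains a cube of $\Reg(R)$. Each point of $G\cap R$ lies in $W(R)$, or in a cube of $\Next(R)$, or within distance $K\delta$ of $X(R)$.
\item[(b)] Each $Q\in\Reg(R)$ satisfies
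\[
A^{-1}\Theta(R)\,\ell(Q)^n\le\nu(Q^*)\le\nu(KQ)\le A\,\Theta(R)\,\ell(Q)^n,
\]
and $\nu(W(R))\lesssim_\rho\sum_{Q\in\Reg(R)}e(Q)$.
\item[(c)] $\sum_{P\in\Next(R)}w(P)\le C_1\rho^{1/2}w(R)$.
\item[(d)] For any finite sets $Z_P\subset P$, $P\in\Next(R)$,
\[
\VV\Big(X(R)\cup\bigcup_PZ_P,\ \ell(R)\Big)\le C_\rho\,\ell(R)^n+C_2\sum_P\VV(Z_P,\ell(P)).
\]
\end{itemize}
The constants $C_1,C_2\ge1$ depend only on $n$ and $d$.
\end{mainlemma}

It is essential that $C_1$ and $C_2$ do not depend on $\rho$, so that the gain in (c) can absorb the loss in (d).

\section{Proof of Theorems \ref{thm:main}, \ref{thm:trunc} and \ref{thm:quant} using the Main Lemma}\label{sec:proof}

Fix $\rho=\rho(n,d)$ so that $C_1C_2\rho^{1/2}\le1/2$. In this section $A$ and $C_\rho$ therefore depend only on $n$ and $d$. We may assume that $C_\rho\ge1$.

\subsection{The corona decomposition}

Let $\nu$ be a finite Borel measure, $R_0$ a dyadic cube, $G\subset R_0$ a nonempty Borel set, and $\lambda>0$. Let $\RR$ be the family of dyadic cubes $Q\subset R_0$ which meet $G$ and satisfy
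\[
\nu(Q^*)\ge A^{-1}\lambda\,\ell(Q)^n,\qquad\nu(KQ)\le A^2\nu(Q^*).
\]

\begin{lemma}\label{lem:corona}
There is a set $\Gamma$, which is the union of the images of at most $C(\Theta(R_0)/\lambda)^{1/2}$ $1$-Lipschitz maps $[0,\ell(R_0)]^n\to\R^d$, such that
\begin{equation}\label{eq:corona}
\nu(G\setminus\Gamma)\le2\lambda^{1/2}w(R_0)+C\sum_{Q\in\RR}e(Q).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\delta$ and let $\Top_0=\{R_0\}$. Call a cube $R\in\Top_k$ \emph{low} if $\Theta(R)<\lambda$, and \emph{small} if it is not low and $\ell(R)\le\delta$. To every other $R\in\Top_k$ we apply the Main Lemma, and we let $\Top_{k+1}$ be the union of the resulting families $\Next(R)$. The family $\Top=\bigcup_k\Top_k$ is finite, and by (c),
\[
\sum_{R\in\Top}w(R)\le2w(R_0).
\]

Define finite sets $Z_R\subset R$, starting from the last generation. Put $Z_R=\varnothing$ if $R$ is low, $Z_R=\{z_R\}$ if $R$ is small, and $Z_R=X(R)\cup\bigcup_{P\in\Next(R)}Z_P$ otherwise. We claim that
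\begin{equation}\label{eq:Vbound}
\VV(Z_R,\ell(R))\le2C_\rho\lambda^{-1/2}w(R).
\end{equation}
This is trivial for low cubes. The other cubes satisfy $\ell(R)^n\le\lambda^{-1/2}w(R)$, which settles the case of small cubes. In the remaining case, (d), (c) and induction give
\[
\VV(Z_R,\ell(R))\le C_\rho\lambda^{-1/2}w(R)+2C_\rho\lambda^{-1/2}\,C_1C_2\rho^{1/2}w(R),
\]
and \eqref{eq:Vbound} follows.

Let $Y_\delta$ be the set of points of $G$ at distance greater than $K\delta$ from $Z_{R_0}$. By (a), $Y_\delta$ is covered by the low cubes and the sets $W(R)$. A low cube satisfies $\nu(R)\le\Theta(R)^{1/2}w(R)\le\lambda^{1/2}w(R)$. The families $\Reg(R)$ are pairwise disjoint by (a), and they are contained in $\RR$ by (b). Hence $\nu(Y_\delta)$ is at most the right hand side of \eqref{eq:corona}.

By \eqref{eq:Vbound}, the set $Z_{R_0}$ is covered by the images of at most $2C_\rho(\Theta(R_0)/\lambda)^{1/2}$ $1$-Lipschitz maps on $[0,\ell(R_0)]^n$, and each image meets $R_0$. Along some sequence $\delta\to0$ the number of maps is constant and the maps converge uniformly. Let $\Gamma$ be the union of the images of the limits. Since $\Gamma$ is closed, each point of $G\setminus\Gamma$ belongs to $Y_\delta$ for all small $\delta$ in the sequence. Fatou's lemma now gives \eqref{eq:corona}.
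\end{proof}

\subsection{The square function estimate}

\begin{lemma}\label{lem:pay}
In the situation above, suppose that $\nu\le\mu$ for a Radon measure $\mu$, and that
\[
\mu(B(x,r))\le2\nu(B(x,r))\qquad\text{for }x\in G,\ 0<r\le K\ell(R_0).
\]
Then, with $c_1=A^{-1}K^{-n}$,
\[
\sum_{Q\in\RR}e(Q)\lesssim\int_{R_0^*}J_\mu\big(y;c_1\lambda,K\ell(R_0)\big)\,d\nu(y).
\]
\end{lemma}

\begin{proof}
Let $Q\in\RR$, take $x\in Q\cap G$, and put $r_Q=6M\sqrt d\,\ell(Q)$. For $y\in Q^*$ and $r_Q\le r\le2r_Q$ we have
\[
3Q^*\subset B(y,r)\subset B(x,3r_Q)\subset KQ .
\]
Therefore $\Theta_\mu(y,r)>c_1\lambda$ and $\mu(B(y,r))\le2\nu(KQ)\le2A^2\nu(Q^*)$. It follows that
\[
e(Q)\le\frac{r^2}{\ell(Q)^2}\,\mu(B(y,r))\,b_\mu(y,r)^2\lesssim\nu(Q^*)\,b_\mu(y,r)^2 .
\]
Averaging in $y$ and $r$, we obtain
\[
e(Q)\lesssim\int_{Q^*}\int_{r_Q}^{2r_Q}b_\mu(y,r)^2\,\frac{dr}r\,d\nu(y).
\]
The sets $Q^*\times[r_Q,2r_Q]$ have bounded overlap, so the lemma follows by summation.
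\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:trunc}}

It is enough to prove Theorem \ref{thm:trunc}. By exhaustion, it suffices to show that every Borel set $E'\subset E$ of positive measure meets some Lipschitz image in positive measure.

A positive $\tau(x)$ may be replaced by a rational number in $[\tau(x),2\tau(x)]$. By Egorov's theorem there are then a number $\tau\ge0$ and a compact set $F\subset E'$, with $\mu(F)>0$, such that $\tau\le2c_0\Theta^{n,*}(\cdot,\mu)$ on $F$ and
\begin{equation}\label{eq:egorov}
\lim_{s\to0}\ \sup_{y\in F}J_\mu(y;\tau,s)=0 .
\end{equation}
Put $\nu=\mu|_F$. By the differentiation theorem for Radon measures \cite[Chapter 2]{Ma}, there are $r_0>0$ and a compact set $G_0\subset F$ of positive measure such that $\mu(B(x,r))\le2\nu(B(x,r))$ for $x\in G_0$ and $r\le r_0$. By the same theorem, we can choose a $\mu$-density point $x_0\in G_0$ of $G_0$ with $\liminf_{r\to0}r^{-d}\mu(B(x_0,r))>0$.

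Let $T=4K\sqrt d$. We claim that there are arbitrarily small $r>0$ such that
\begin{equation}\label{eq:start}
\mu(B(x_0,Tr))\le T^{d+1}\mu(B(x_0,r))\qquad\text{and}\qquad\Theta_\mu(x_0,r)\ge\frac{\tau}{4c_0}.
\end{equation}
Call $r$ doubling if the first inequality holds. If no small radius were doubling, then $r^{-d}\mu(B(x_0,r))$ would tend to $0$ along a geometric sequence. This proves the claim when $\tau=0$.

Suppose that $\tau>0$, and fix $r_1>0$. Take a small $s$ with $\Theta_\mu(x_0,s)\ge\tau/(4c_0)$. If none of the radii $T^js\le r_1$, $j\ge0$, were doubling, we would have
\[
\mu(B(x_0,Tr_1))\ge(r_1/s)^{d+1}s^n\,\tau/(4c_0),
\]
which is false for $s$ small enough. So the first doubling radius $r=T^js$ is at most $r_1$. It satisfies $\Theta_\mu(x_0,r)\ge\Theta_\mu(x_0,s)$, and the claim follows.

Take a small $r$ as in \eqref{eq:start}. Let $B=B(x_0,r)$ and $\lambda=\kappa\,\Theta_\mu(x_0,r)$, where $\kappa>0$ will be fixed in a moment, and set $c_0=c_1\kappa/4$. Then $c_1\lambda\ge\tau$. Cover $G_0\cap B$ by at most $2^d$ dyadic cubes $R_0$ which meet it and have side length in $(2r,4r]$. Each of them satisfies $KR_0\subset B(x_0,Tr)$, so
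\[
\nu(R_0^*)\lesssim\mu(B),\qquad\lambda^{1/2}w(R_0)\lesssim\kappa^{1/2}\mu(B).
\]
Apply Lemmas \ref{lem:corona} and \ref{lem:pay} to each $R_0$, with $G=G_0\cap R_0$. We get a finite union $\Gamma$ of Lipschitz images such that
\[
\mu(G_0\cap B\setminus\Gamma)\le C\Big(\kappa^{1/2}+\sup_{y\in F}J_\mu(y;\tau,4Kr)\Big)\mu(B).
\]
Fix $\kappa=\kappa(n,d)$ with $C\kappa^{1/2}\le1/4$. For $r$ small, the right hand side is at most $\mu(B)/2$ by \eqref{eq:egorov}, while $\mu(G_0\cap B)>\mu(B)/2$. Hence $\mu(E'\cap\Gamma)>0$. \qed

\subsection{Proof of Corollary \ref{cor} and Theorem \ref{thm:quant}}

At scales where $\Theta_\mu>\tau>0$ we have $b_\mu^2\le(1+\tau^{-1})\beta_{\mu,2}^2/(1+\Theta_\mu)$. So part (a) of the corollary follows from Theorem \ref{thm:trunc}. In part (b), sufficiency is Theorem \ref{thm:main}. Conversely, an $n$-rectifiable measure satisfies \eqref{eq:AT} a.e.\ by \cite{To1}, and by \cite[Lemma 2.7]{BS1},
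\begin{equation}\label{eq:lowerdens}
\Theta^n_*(x,\mu)>0\quad\text{$\mu$-a.e.\ whenever $\mu$ is Federer $n$-rectifiable.}
\end{equation}
These two facts imply \eqref{eq:main}.

For Theorem \ref{thm:quant}, apply Lemmas \ref{lem:corona} and \ref{lem:pay} with $\nu=\mu$, $G=R_0=[0,1)^d$ and $\lambda=\eta^2/4$. Here $w(R_0)=\Theta(R_0)=1$, so we obtain the required measure estimate with $N\lesssim1/\eta$ maps on $[0,1]^n$. We may assume that all their images meet $R_0$. Place the $N$ domains at mutual distances at least $3\sqrt d$ in a cube of side length $\lesssim N^{1/n}$. The resulting map is $1$-Lipschitz, and it remains to extend it and rescale its domain. \qed

\section{Proof of the Main Lemma}\label{sec:MLproof}

In this section $\rho\le1/K$ is again an arbitrary power of $2$, and dependence on it is always indicated. We write $\theta=\Theta(R)$ and $\ell_k=2^{-k}\ell(R)$. The constant $\ve>0$ will be chosen small enough, depending on $\rho$, $n$ and $d$.

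\subsection{The stopping conditions}

We say that a dyadic cube $Q\subset R$ is
\begin{itemize}
\item \emph{heavy} if $\nu(KQ)>A\theta\,\ell(Q)^n$;
\item \emph{thin} if there is an affine $(n-1)$-plane $V$ such that
\[
\nu\big(\{y\in Q^*:\dist(y,V)>\rho\,\ell(Q)\}\big)<A^{-1}\theta\,\ell(Q)^n .
\]
\end{itemize}
Let $\Act_0=\{R\}$. Given a family $\Act_k$ of cubes of side length $\ell_k$, we perform three steps.

\smallskip
\emph{Step 1.} Suppose that some cube $Q\in\Act_k$, not yet removed, is heavy, or thin, or has side length $\delta$. Put $Q$ in $\Stop$, and remove all the remaining cubes of $\Act_k$ that are contained in $MQ$, including $Q$. Let $S(Q)$ be the union of the cubes just removed. Repeat this as long as possible.

\emph{Step 2.} Put all the cubes that survive Step 1 in $\Reg(R)$. Such a cube also goes in $\Bad$ if
\[
e(Q)>\ve^2\theta\,\ell(Q)^n\qquad\text{or}\qquad\dist(Q,L_Q)>\ell(Q).
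\]
The other surviving cubes form the family $\GG_k$.

\emph{Step 3.} A cube $Q\in\GG_k$ goes in $\Tree$ if $L_Q$ is the graph over $L_R$ of an affine map of slope at most $1/10$, and it goes in $\Tilt$ otherwise. The family $\Act_{k+1}$ consists of the children, meeting $G$, of the cubes of $\GG_k\cap\Tree$.

\smallskip
The process ends at the latest when $\ell_k=\delta$. Write $\Act=\bigcup_k\Act_k$ and $\GG=\bigcup_k\GG_k$. The proper ancestors in $R$ of a cube of $\Act$ all belong to $\Tree$.

For $Q\in\Stop$ with $\ell(Q)>\delta$, let $\mathcal N(Q)$ be the family of dyadic cubes of side length $\rho\ell(Q)$ which are contained in $S(Q)$ and meet $G$. If $\ell(Q)=\delta$, put $\mathcal N(Q)=\varnothing$. Define
\[
\Next(R)=\bigcup_{Q\in\Stop}\mathcal N(Q),\qquad X(R)=\{z_Q:Q\in\Stop\},\qquad W(R)=\bigcup_{Q\in\Bad\cup\Tilt}Q .
\]
The sets $S(Q)$ and the cubes of $\Bad\cup\Tilt$ are pairwise disjoint and cover $G\cap R$. No cube of $\Reg(R)$ is contained in a removed cube. This proves (a).

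The cubes of $\Reg(R)$ are neither heavy nor thin, which gives the first assertion of (b). If $Q\in\Bad$, then either $\nu(Q)\le A\theta\ell(Q)^n\le A\ve^{-2}e(Q)$, or $\nu(Q)\le e(Q)$. So (b) will follow from an estimate for the mass of the cubes of $\Tilt$.

\subsection{The geometry of the tree}

The following standard lemma is proved in the Appendix.

\begin{lemma}\label{lem:planes}
Let $Q,Q'\in\GG$ satisfy $\ell(Q)\le\ell(Q')\le2\ell(Q)$ and $|z_Q-z_{Q'}|\le M\ell(Q)$. Put
\[
t(Q,Q')=\Big(\frac{e(Q)+e(Q')}{\theta\,\ell(Q)^n}\Big)^{1/2}\lesssim\ve .
\]
Then, for all $y\in L_Q\cup L_{Q'}$,
\[
\dist(y,L_Q)+\dist(y,L_{Q'})\lesssim_\rho t(Q,Q')\,\big(\ell(Q)+|y-z_Q|\big).
\]
\end{lemma}

Choose orthonormal coordinates in which $L_R=\R^n\times\{0\}$, and let $\pi$ be the orthogonal projection onto $\R^n$. Write $u_Q=\pi(z_Q)$.

\begin{lemma}\label{lem:graph}
For all $Q,Q'\in\Act$,
\[
|z_Q-z_{Q'}|\le\max\Big(3|u_Q-u_{Q'}|,\ 20\sqrt d\,\big(\ell(Q)+\ell(Q')\big)\Big).
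\]
\end{lemma}

\begin{proof}
Suppose that $D=|z_Q-z_{Q'}|>20\sqrt d\,(\ell(Q)+\ell(Q'))$. Let $\ell$ be the least power of $2$ with $\ell\ge D/\sqrt d$. Then $20(\ell(Q)+\ell(Q'))<\ell\le\ell(R)$. The ancestors $P,P'$ of $Q,Q'$ of side length $\ell$ thus belong to $\Tree$, and $|z_P-z_{P'}|\le2\sqrt d\,\ell$.

For every proper ancestor $S\subset R$ of $Q$ we have $\dist(z_Q,L_S)\le2\sqrt d\,\ell(S)$, because $S\notin\Bad$. In particular, $z_Q$ is within $4\sqrt d\,\ell(Q)$ of the plane of its parent. By Lemma \ref{lem:planes}, passing from $L_S$ to the plane of the parent of $S$ increases the distance to $z_Q$ by at most $C_\rho\ve\,\ell(S)$. We argue in the same way for $Q'$, and finally pass from $L_{P'}$ to $L_P$. Summing the geometric series, for $\ve$ small we get
\[
\dist(z_Q,L_P)+\dist(z_{Q'},L_P)\le4\sqrt d\,\big(\ell(Q)+\ell(Q')\big)+C_\rho\ve\,\ell\le D/4 .
\]
The plane $L_P$ has slope at most $1/10$. Hence
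\[
\tfrac34D\le1.01\,\big(|u_Q-u_{Q'}|+\tfrac14D\big),
\]
which implies $D\le3|u_Q-u_{Q'}|$.
\end{proof}

Let $Q,Q'\in\Stop$ be distinct, with $Q$ selected first. The ancestor of $Q'$ of side length $\ell(Q)$, which may be $Q'$ itself, was still present after the selection of $Q$. So it is disjoint from $MQ$, and
\[
|z_Q-z_{Q'}|\ge\tfrac12M\ell(Q)>25\sqrt d\,\big(\ell(Q)+\ell(Q')\big).
\]
By Lemma \ref{lem:graph},
\begin{equation}\label{eq:sep}
|u_Q-u_{Q'}|\ge\tfrac13|z_Q-z_{Q'}|>\ell(Q)+\ell(Q')\qquad\text{for distinct }Q,Q'\in\Stop .
\end{equation}
Thus the balls $B(u_Q,\ell(Q))\subset\R^n$, $Q\in\Stop$, are disjoint. They lie in a ball of radius $C\ell(R)$, so
\begin{equation}\label{eq:pack}
\sum_{Q\in\Stop}\ell(Q)^n\lesssim\ell(R)^n .
\end{equation}

\subsection{The measure of the tilted cubes}

The next lemma completes the proof of (b).

\begin{lemma}
We have $\displaystyle\nu\Big(\bigcup_{Q\in\Tilt}Q\Big)\lesssim_\rho\sum_{Q\in\GG}e(Q)$.
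\end{lemma}

\begin{proof}
We may assume that $R\in\Tree$. Let $Q\in\GG$. If $Q\ne R$, its parent belongs to $\Tree$. So by Lemma \ref{lem:planes}, $L_Q$ is the graph of an affine map $a_Q:\R^n\to\R^{d-n}$ of slope at most $1/5$. Note that $a_R=0$.

Let $B_Q=B(u_Q,\sqrt d\,\ell(Q))\subset\R^n$. Suppose that $Q\in\GG_k$, $Q'\in\GG_k\cup\GG_{k-1}$, and $3B_Q$ meets $3B_{Q'}$. Then $|z_Q-z_{Q'}|\le60\sqrt d\,\ell_k$ by Lemma \ref{lem:graph}. Hence each cube occurs in a bounded number of such pairs, and Lemma \ref{lem:planes} gives
\begin{equation}\label{eq:aa}
|a_Q-a_{Q'}|+\ell_k|\nabla a_Q-\nabla a_{Q'}|\lesssim_\rho t(Q,Q')\,\ell_k\qquad\text{on }3B_Q .
\end{equation}

By the bounded overlap, there are smooth functions $\varphi_Q\ge0$, $Q\in\GG_k$, supported in $3B_Q$, such that $|\nabla^j\varphi_Q|\lesssim\ell_k^{-j}$ for $j=0,1,2$ and
\[
\sum_{Q\in\GG_k}\varphi_Q=1\qquad\text{on }O_k:=\bigcup_{Q\in\GG_k}2B_Q .
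\]
We have $O_k\subset O_{k-1}$. For $k\ge1$ define
\[
D_k=\sum_{Q\in\GG_k}\ \sum_{Q'\in\GG_{k-1}}\varphi_Q\varphi_{Q'}\,(a_Q-a_{Q'}),
\]
and let $g=\sum_kD_k$, which is a finite sum. By induction,
\[
D_1+\dots+D_k=\sum_{Q\in\GG_k}\varphi_Qa_Q\qquad\text{on }O_k .
\]
By \eqref{eq:aa}, $|D_k|\lesssim_\rho\ve\ell_k$. These two facts, and \eqref{eq:aa} again, show that
\begin{equation}\label{eq:ga}
|g-a_Q|\lesssim_\rho\ve\,\ell(Q)\qquad\text{on }B_Q,\text{ for all }Q\in\GG .
\end{equation}

Put $\sigma_k^2=\theta^{-1}\sum_{Q\in\GG_k\cup\GG_{k-1}}e(Q)$. From \eqref{eq:aa} we also get $\|\nabla^jD_k\|_2\lesssim_\rho\ell_k^{1-j}\sigma_k$ for $j=0,1,2$. So, for $i\le k$,
\[
\Big|\int\nabla D_i\cdot\nabla D_k\Big|=\Big|\int\Delta D_i\cdot D_k\Big|\lesssim_\rho2^{i-k}\sigma_i\sigma_k .
\]
Consequently
\begin{equation}\label{eq:grad}
\|\nabla g\|_2^2\lesssim_\rho\sum_k\sigma_k^2\lesssim\theta^{-1}\sum_{Q\in\GG}e(Q).
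\end{equation}

If $Q\in\Tilt$, the slope of $a_Q$ exceeds $1/10$. For $\ve$ small, \eqref{eq:ga} then shows that the mean oscillation of $g$ on $B_Q$ is $\gtrsim\ell(Q)$. By Poincar\'e's inequality,
\[
\int_{B_Q}|\nabla g|^2\gtrsim\ell(Q)^n .
\]
Choose a subfamily $\mathcal S\subset\Tilt$ with pairwise disjoint balls $B_Q$, such that for every $Q'\in\Tilt$ the ball $B_{Q'}$ meets some $B_Q$ with $Q\in\mathcal S$ and $\ell(Q)\ge\ell(Q')$. In that case $Q'\subset Q^*$ by Lemma \ref{lem:graph}. Since the cubes of $\mathcal S$ are not heavy,
\[
\nu\Big(\bigcup_{Q'\in\Tilt}Q'\Big)\le\sum_{Q\in\mathcal S}\nu(Q^*)\le A\theta\sum_{Q\in\mathcal S}\ell(Q)^n\lesssim A\theta\,\|\nabla g\|_2^2 .
\]
The lemma now follows from \eqref{eq:grad}.
\end{proof}

\subsection{The packing condition}

We turn to (c). Let $Q\in\Stop$. Since $KQ\subset KR$, the Hardy--Littlewood maximal function in $\R^n$ of the image measure $\pi_\#(\nu|_{KR})$ is $\gtrsim\Theta(Q)$ on $B(u_Q,\ell(Q))$. These balls are disjoint. So the weak $(1,1)$ inequality and \eqref{eq:pack} give
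\[
\sum_{Q\in\Stop:\ \Theta(Q)>t}\ell(Q)^n\lesssim\min(1,\theta/t)\,\ell(R)^n\qquad\text{for }t>0 .
\]
Recall that $w(Q)=\Theta(Q)^{1/2}\ell(Q)^n$, and that $\Theta(Q)>A\theta$ for heavy cubes. Integrating against $t^{-1/2}\,dt$, we obtain
\begin{equation}\label{eq:kolm}
\sum_{Q\in\Stop}w(Q)\lesssim w(R),\qquad\sum_{Q\in\Stop\text{ heavy}}w(Q)\lesssim A^{-1/2}w(R).
\end{equation}

Now let $Q\in\Stop$ with $\ell(Q)>\delta$, so that $Q$ is heavy or thin. The family $\mathcal N(Q)$ has $\lesssim\rho^{-d}$ elements. The cubes $KP$, $P\in\mathcal N(Q)$, have bounded overlap, and they lie in $Q^*$ because $K\rho\le1$. By the Cauchy--Schwarz inequality, every subfamily $\mathcal F\subset\mathcal N(Q)$ satisfies
\begin{equation}\label{eq:CS}
\sum_{P\in\mathcal F}w(P)\lesssim\nu\Big(\bigcup_{P\in\mathcal F}KP\Big)^{1/2}\big(\#\mathcal F\cdot\rho^n\ell(Q)^n\big)^{1/2}.
\end{equation}
In particular $\sum_{P\in\mathcal N(Q)}w(P)\lesssim\rho^{(n-d)/2}w(Q)$. By \eqref{eq:kolm} and the choice of $A$, the total contribution of the heavy cubes is
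\[
\lesssim\rho^{(n-d)/2}A^{-1/2}w(R)=\rho^{1/2}w(R).
\]

Suppose that $Q$ is thin, and let $V$ be the corresponding $(n-1)$-plane. There are $\lesssim\rho^{1-n}$ cubes $P\in\mathcal N(Q)$ for which $KP$ meets the closed $\rho\ell(Q)$-neighborhood of $V$. For the other cubes $P$, the union of the sets $KP$ has mass less than $A^{-1}\theta\ell(Q)^n$. Applying \eqref{eq:CS} to these two subfamilies, we get
\[
\sum_{P\in\mathcal N(Q)}w(P)\lesssim\rho^{1/2}w(Q)+\big(A^{-1}\rho^{n-d}\theta\big)^{1/2}\ell(Q)^n
=\rho^{1/2}\big(w(Q)+\theta^{1/2}\ell(Q)^n\big).
\]
By \eqref{eq:kolm} and \eqref{eq:pack}, the sum of this over $Q$ is $\lesssim\rho^{1/2}w(R)$. This proves (c).

\subsection{The parametrization}

It remains to prove (d). For $Q\in\Stop$, let
\[
Z^Q=\{z_Q\}\cup\bigcup_{P\in\mathcal N(Q)}Z_P\subset MQ .
\]
Lemma \ref{lem:glue}, with $m=1$, gives $\VV(Z_P,\ell(Q))\lesssim\ell(Q)^n+\VV(Z_P,\ell(P))$ for each $P\in\mathcal N(Q)$. By subadditivity,
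\[
\VV(Z^Q,\ell(Q))\lesssim\rho^{-d}\ell(Q)^n+\sum_{P\in\mathcal N(Q)}\VV(Z_P,\ell(P)).
\]
By \eqref{eq:sep}, the sets $Z^Q$, the lengths $\ell(Q)$ and the points $u_Q$ satisfy the hypotheses of Lemma \ref{lem:glue}, with $\ell=\ell(R)$ and $\Lambda$ depending only on $d$. That lemma and \eqref{eq:pack} yield
\[
\VV\Big(\bigcup_{Q\in\Stop}Z^Q,\ell(R)\Big)\lesssim\rho^{-d}\ell(R)^n+\sum_{P\in\Next(R)}\VV(Z_P,\ell(P)).
\]
This is (d), and the Main Lemma is proved. \qed

\section{Weights, exponents and the converse}\label{sec:ex}

All the measures in this section are supported in $\R^n\times\R\subset\R^d$.

\subsection{Proof of Theorem \ref{thm:sharp}}

The measure will be a product $\mu=u\times v$. Put $\eta_k=2^{-k-3}$ and $g_0=1$. For $k\ge1$ we choose, in this order, numbers $s_k\in(0,1]$ and $U_k\ge1$, an integer $N_k\ge kU_k$, and a number $h_k>0$ with
\[
h_k\le\eta_ks_k,\qquad h_k\le\eta_{k-1}^{n+1}g_{k-1}.
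\]
Then we set $g_k=\eta_k^{N_k+1}h_k$. Further conditions on $U_k$ and $N_k$ are imposed at the end.

Let $v$ be the law of $t=\sum_{k\ge1}t_k$, where the \emph{digits} $t_k$ are independent. The digit $t_k$ equals $0$ with probability $1/2$, and it takes each of the values $\eta_k^jh_k$, $1\le j\le N_k$, with probability $1/(2N_k)$. We have $\sum_{i\ge k}t_i\le h_k$. So, if the digits of $t$ and $t'$ first differ at the index $k$, then
\begin{equation}\label{eq:digits}
|t-t'|\ge(1-2\eta_k)\max(t_k,t_k')>g_k .
\end{equation}

The probability measure $u$ on $[0,1]^n$ will satisfy
\begin{equation}\label{eq:u}
u(B(y,r))\sim U_kr^n\qquad\text{for }y\in\supp u,\ \eta_kg_k\le r\le s_k .
\end{equation}
In cases (b) and (c), $u$ is Lebesgue measure and $s_k=U_k=1$. In case (a) we use a Cantor construction starting from $[0,1]^n$. Divide each cube of stage $k-1$ into equal subcubes of diameter at most $\eta_{k-1}g_{k-1}/2$, and shrink each subcube about its center to side length $s_k$. The resulting cubes form stage $k$, and $u$ gives them equal mass, which we write as $U_ks_k^n$. Then \eqref{eq:u} holds, and $U_k$ can be made as large as we wish by taking $s_k$ small.

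Let $x=(y,t)\in\supp\mu$. If $t_k\ne0$, then $\Theta_\mu(x,g_k)\lesssim U_k/N_k\le1/k$ by \eqref{eq:digits} and \eqref{eq:u}. Almost every $t$ has infinitely many nonzero digits, so $\Theta^n_*(x,\mu)=0$ a.e. Applying \eqref{eq:lowerdens} to the restriction of $\mu$ to any Lipschitz image, we see that $\mu$ is purely unrectifiable.

Next we estimate the integral over $g_k\le r\le g_{k-1}$. By \eqref{eq:digits}, the points of $B(x,r)\cap\supp\mu$ have heights $t'$ that share their first $k-1$ digits with $t$. Let $m_k$ be the $v$-measure of the set of all such heights, and let $L$ be the horizontal plane at height $\sum_{i<k}t_i$. We distinguish four ranges of $r$.

\begin{itemize}
\item[(i)] If $r>s_k$, then $b_{\mu,p}(x,r)\le h_k/r$, as the plane $L$ shows.
\item[(ii)] If $r<(1-2\eta_k)t_k$, then only heights with $t'_k=t_k$ occur, so $b_{\mu,p}(x,r)\le h_{k+1}/r$.
\item[(iii)] If $(1-2\eta_k)t_k\le r<(1+4\eta_k)t_k$, we use $b_{\mu,p}\le1$.
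\end{itemize}
These three ranges contribute $\lesssim\eta_k$ to $\int b_{\mu,p}^2\,dr/r$.

\begin{itemize}
\item[(iv)] Suppose that $(1+4\eta_k)t_k\le r\le s_k$.
\end{itemize}
The heights $t'$ as above with $t'_k=0$ have total measure $m_k/2$, and they satisfy $|t'-t|\le t_k+h_{k+1}\le(1-\eta_k)r$. So $B(x,r)$ contains $B(y,\eta_kr)\times\{t'\}$ for each of them. By \eqref{eq:u},
\begin{equation}\label{eq:range}
c\,\eta_k^nU_km_k\le\Theta_\mu(x,r)\le C\,U_km_k .
\end{equation}
Every height that occurs in $B(x,r)$ has $t_k'\le3r$. Let $a(r)$ be the largest possible value of the $k$-th digit that does not exceed $3r$. Using the plane $L$, we find
\[
b_{\mu,p}(x,r)^p\lesssim\eta_k^{-n}\Big(\frac{h_{k+1}^p}{r^p}+\frac{a(r)^p}{N_kr^p}\Big).
\]
Moreover $\int_0^\infty(a(r)/r)^2\,dr/r\lesssim N_k$ and $h_{k+1}\le\eta_k^{n+1}g_k$.

Let $\omega_k(x)$ be the supremum of $\omega$ on the interval appearing in \eqref{eq:range}. Altogether,
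\begin{equation}\label{eq:stage}
\int_{g_k}^{g_{k-1}}b_{\mu,p}(x,r)^2\,\omega(\Theta_\mu(x,r))\,\frac{dr}r\lesssim\eta_k+\eta_k^{-2n}N_k^{1-2/p}\omega_k(x).
\end{equation}
It remains to make the last term at most $\eta_k$ for all large $k$.

In case (c), we take $N_k$ large enough.

In case (a), note that $m_k\ge\prod_{i<k}(2N_i)^{-1}$. So we can choose $U_k$ so large that, for all $x$, the left endpoint in \eqref{eq:range} exceeds $k$ and $\omega_k(x)\le\eta_k^{2n+1}$. Since $r=h_k$ belongs to range (iv), we also get $\Theta^{n,*}(x,\mu)=\infty$.

In case (b), choose $N_i$ so large that $\omega\le\eta_{2i}^{2n+1}$ on $(0,C/N_i]$, with $C$ as in \eqref{eq:range}. By the Borel--Cantelli lemma, for a.e.\ $t$ and all large $k$ there is an index $i\in[k/2,k)$ with $t_i\ne0$. Then $m_k\le1/N_i$, and so $\omega_k(x)\le\eta_k^{2n+1}$.

In all three cases, summing \eqref{eq:stage} over $k$ completes the proof. \qed

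\subsection{Proof of Theorem \ref{thm:nogo}}

For an integer $m\ge1$, put
\[
\ell_j=\big(2^{-(m+1)j}(j+1)^{-2}\big)^{1/m},\qquad j\ge0 .
\]
The ratios $\ell_{j+1}/\ell_j$ lie between $2^{-(m+3)/m}$ and $2^{-(m+1)/m}<1/2$. Starting from $[0,1]^{m+1}$, replace each cube of generation $j$ by its $2^{m+1}$ corner cubes of side length $\ell_{j+1}$. Let $\xi_m$ be the natural probability measure on the limit set. A cube of generation $j$ has mass $(j+1)^2\ell_j^m$, and distinct cubes of that generation are at distance at least $\gamma\ell_j$, for some $\gamma=\gamma(m)>0$. Define
\[
\mu_1=\xi_1\times\mathcal L^{n-1}|_{[0,1]^{n-1}},\qquad\mu_2=\xi_n .
\]

The estimate for $\Theta_{\mu_i}$ follows at once. Each ball $B(x,r)$ as in the statement contains a product set, with mass comparable to that of the ball, on which the normalized measure is a product of $n+1$ measures on the line, each of variance $\gtrsim r^2$. On this set every linear functional of norm one on $\R^{n+1}$ has variance $\gtrsim r^2$. Each $n$-plane in $\R^d$ is orthogonal to some unit vector of $\R^{n+1}$, and so $b_{\mu_i}(x,r)\sim1$.

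For $m=1$ we have $\sum_j4^j\ell_j<\infty$. Joining the center of each square to the centers of its children gives a tree of finite length, whose closure contains $\supp\xi_1$. Hence $\supp\xi_1$ lies on a Lipschitz curve, and $\supp\mu_1$ lies in a Lipschitz image.

Now take $m=n\ge2$. Let $\Gamma$ be the image of a $1$-Lipschitz map $f$ defined on a closed cube of $\R^n$, and put $\sigma=\mu_2|_\Gamma$. For a cube $Q$ of generation $j$, define
\[
O(Q)=f^{-1}(Q)+B(0,\gamma\ell_j/3)\subset\R^n,\qquad\phi(Q)=|O(Q)|^{1/n}.
\]
The sets $O(P)$, where $P$ runs over the children of $Q$, are disjoint. The $\gamma\ell_j/6$-neighborhood of their union is contained in $O(Q)$. If $\sigma(Q)>0$, this union is nonempty, and the Brunn--Minkowski inequality \cite[3.2.41]{Fe} gives
\[
\phi(Q)\ge\Big(\sum_P\phi(P)^n\Big)^{1/n}+c\,\ell_j .
\]
Multiply by $\sigma(Q)^{1-1/n}$. By H\"older's inequality and the bound $\sigma(Q)\le(j+1)^2\ell_j^n$,
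\[
\phi(Q)\,\sigma(Q)^{1-1/n}\ge\sum_P\phi(P)\,\sigma(P)^{1-1/n}+c\,(j+1)^{-2/n}\sigma(Q).
\]
This also holds when $\sigma(Q)=0$. Iterating from $Q_0=[0,1]^{n+1}$, we obtain
\[
\phi(Q_0)\ge c\,\mu_2(\Gamma)\sum_{j\ge0}(j+1)^{-2/n}.
\]
The left hand side is finite and the series diverges. So $\mu_2(\Gamma)=0$. \qed

\section{Appendix: Proof of Lemma \ref{lem:planes}}

We follow the usual argument; compare \cite[Section 5]{DS} and \cite[Section 6]{AT}. Write $\ell=\ell(Q)$. The hypotheses imply that $Q^*\subset3Q^*\cap3(Q')^*$. Take a small number $s>2A^{1/2}t(Q,Q')$, which is possible if $\ve$ is small, and let
\[
Y=\big\{y\in Q^*:\dist(y,L_Q)^2+\dist(y,L_{Q'})^2\le s^2\ell^2\big\}.
\]
By Chebyshev's inequality,
\[
\nu(Q^*\setminus Y)\le s^{-2}\big(e(Q)+4e(Q')\big)<A^{-1}\theta\ell^n .
\]
Since $Q$ is not thin, $Y$ contains a point at distance greater than $\rho\ell$ from any given $(n-1)$-plane. So we can choose $y_0,\dots,y_n\in Y$ such that each $y_i$, $i\ge1$, is at distance greater than $\rho\ell$ from the affine span of the preceding points. The vectors $(y_i-y_0)/\ell$ are bounded, and their Gram determinant is at least $\rho^{2n}$.

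Let $y_i'$ be the orthogonal projection of $y_i$ onto $L_Q$. If $s$ is small enough in terms of $\rho$, the Gram determinant of the vectors $(y'_i-y'_0)/\ell$ is at least $\rho^{2n}/2$. Hence every $y\in L_Q$ is an affine combination $\sum_i\alpha_iy_i'$ with
\[
\sum_i|\alpha_i|\lesssim_\rho1+|y-z_Q|/\ell .
\]
The affine map that sends a point to its difference with its projection onto $L_{Q'}$ has norm at most $2s\ell$ at each $y_i'$. Therefore
\[
\dist(y,L_{Q'})\lesssim_\rho s\,\big(\ell+|y-z_Q|\big)\qquad\text{for }y\in L_Q .
\]
The same argument applies with the two planes interchanged. Letting $s$ decrease to $2A^{1/2}t(Q,Q')$ proves the lemma. \qed

\end{document}
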